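# The Weisfeiler–Leman dimension is hard to approximate: 2 versus $n^{1-\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The graphs identified by color refinement, the 1-dimensional Weisfeiler–Leman algorithm, can be recognized in quasilinear time. We show that recognizing the graphs identified by the $k$-dimensional algorithm is coNP-hard for every fixed $k\ge2$. More strongly, for every $\varepsilon>0$ it is NP-hard to distinguish $n$-vertex graphs of Weisfeiler–Leman dimension at least $n^{1-\varepsilon}$ from graphs of dimension at most 2. This holds for uncolored graphs and for graphs with bounded color classes. It follows that testing separability of coherent configurations is coNP-hard. The proof combines a non-abelian version of the Cai–Fürer–Immerman construction with quantum LDPC codes.

## 1. Introduction

Graphs are simple and may be vertex-colored. Write $G\equiv_kH$ if the $k$-dimensional Weisfeiler–Leman algorithm ($k$-WL) does not distinguish $G$ from $H$. Equivalently, $G$ and $H$ satisfy the same sentences of $(k+1)$-variable counting logic $C^{k+1}$ [4]. Equivalently again, Duplicator wins the bijective $(k+1)$-pebble game on them [8].

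The algorithm *identifies* $G$ if $G\equiv_kH$ implies $G\cong H$. The least such $k$ is the *WL dimension* $\dim G$. It is at most the number $n$ of vertices.

### Previous results

Arvind, Köbler, Rattan and Verbitsky [1], and independently Kiefer, Schweitzer and Selman [11], characterized the graphs identified by 1-WL. These graphs can be recognized in time $O((n+m)\log n)$, where $m$ is the number of edges. The natural next question is whether the range of the classical algorithm 2-WL, or of any $k$-WL, also has an efficient characterization. The best previous results are as follows.

* Fuhlbrück, Köbler and Verbitsky [6] gave a polynomial-time test for $k=2$ and color classes of size at most 4.
* Lichter, Raßmann and Schweitzer [13] gave polynomial-time tests for every fixed $k$ when the color classes have size at most 5, or have bounded size and abelian automorphism groups.
* For fixed $k$, the best lower bound was P-hardness [1, 13]. The authors of [13] remark that "there is no apparent reason why the identification problem should not be polynomial-time decidable."
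* When $k$ is part of the input, the problem is NP-hard [13]; see also [17]. The reduction in [13] is from treewidth, so it gives no hardness for fixed $k$.

### New results

**Theorem 1.** *For every $\varepsilon>0$ there are a constant $c$ and a polynomial-time algorithm that maps a Boolean formula $\varphi$ to a colored graph $G$, with $n\ge|\varphi|$ vertices and color classes of size at most $c$, such that:*

* *if $\varphi$ is unsatisfiable, then $\dim G\le2$;*
* *if $\varphi$ is satisfiable, then $\dim G\ge n^{1-\varepsilon}$.*

*The same gap can be produced with uncolored graphs.*

**Corollary 2.**

1. *For every fixed $k\ge2$, deciding whether $k$-WL identifies a graph is coNP-hard. There is a constant $c$, independent of $k$, such that the problem is coNP-complete for color classes of size at most $c$.*
2. *Unless P = NP, the WL dimension cannot be approximated in polynomial time within a factor $n^{1-\varepsilon}$, for any $\varepsilon>0$.*
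3. *Deciding whether a coherent configuration is separable is coNP-hard, even for fibers of bounded size.*
4. *For every fixed $k\ge3$, deciding whether a colored graph is definable in $k$-variable first-order logic is coNP-hard, with or without counting.*

Thus, unless P = NP, dimension 1 is the only dimension with an efficient characterization. The exponent in part 2 is optimal, since the factor $n$ is trivial.

### Idea of the proof

In the Cai–Fürer–Immerman construction [4], a graph encodes a homogeneous linear system over $\mathbb F_2$. The graphs that WL confuses with it arise by changing the right-hand sides. The undetectable changes form a vector space, which is why the abelian case is tractable.

We couple copies of a linear system through the dihedral group of order 8. The changes that pass all local tests must then satisfy *quadratic* equations of our choice. This is a combinatorial form of the classical fact that the cup product obstructs lifting to the Heisenberg group. To obtain the gap $n^{1-\varepsilon}$, we need highly expanding linear systems with a sparse bilinear pairing. A quantum LDPC code with boundedly many logical qubits provides them.

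Several ingredients adapt known ideas.

* Encodings of coset constraints as graphs appear in [3].
* Deriving local consistency from expansion is standard; see [9] for its use with quantum codes.
* Lemma 6 is a version of code surgery [18].
* Section 6 uses quantum Tanner codes [12] on cyclic lifts [14], with an expansion argument in the style of [5, 12]. The additional step there is to tune the code to have dimension exactly two.

**Conventions.** Fix a large integer $d$. The growing parameter is $L$, a sufficiently large power of two. Constants in $O(\cdot)$ and $\Omega(\cdot)$, and the word "bounded", may depend on $d$ only. We write $|x|$ for Hamming weight and identify sets with their indicator vectors. Linear algebra is over $\mathbb F_2$ until Section 6.

## 2. From coset systems to graphs

A *coset system* consists of the following data.

* *Variables* $v$, each with a finite group $\Gamma_v$. For a set $S$ of variables put $\Gamma_S=\prod_{v\in S}\Gamma_v$.
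* *Constraints* $c$, each with a set $S_c$ of variables (its *scope*) and a subgroup $\Lambda_c\le\Gamma_{S_c}$.
* *Tests* $t$, each a set of constraints, with scope $S_t=\bigcup_{c\in t}S_c$.

Every single constraint counts as a test. By adding vacuous constraints, we assume that every variable lies in some scope.

A *twist* $R$ chooses a left coset $R_c$ of each $\Lambda_c$. The trivial twist is $\Lambda=(\Lambda_c)$. A tuple *satisfies* $c$ if its restriction to $S_c$ lies in $R_c$. Let $R_t\subseteq\Gamma_{S_t}$ be the set of tuples satisfying all $c\in t$. If nonempty, it is a left coset of $\Lambda_t$.

The twist is *locally solvable* if every $R_t$ is nonempty. It is *solvable* if one tuple satisfies all constraints.

A system of constraints is *$b$-consistent* if there are nonempty sets $P_S\subseteq\Gamma_S$, for all $|S|\le b$, such that:

* every element of $P_S$ satisfies every constraint whose scope lies in $S$;
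* $P_S$ is the projection of $P_{S'}$ whenever $S\subseteq S'$.

For a locally solvable $R$, define a colored graph $G(R)$ as follows.

* The *gadget* of a variable $v$ has a color class $\Gamma_v$. For each $h\in\Gamma_v$ it has two further classes $\{(a,h,1):a\in\Gamma_v\}$ and $\{(a,h,2):a\in\Gamma_v\}$, with edges
$$a\;-\;(a,h,1)\;-\;(a,h,2)\;-\;ah.$$
* Each test $t$ has a color class $R_t$. A vertex $g\in R_t$ is adjacent to $g_v\in\Gamma_v$ for each $v\in S_t$.

An automorphism of a gadget commutes with all right multiplications. Hence the automorphisms of the gadget are exactly the left multiplications.

**Lemma 3.** *Let $r\ge1$ bound the sizes of the scopes of all tests.*

(a) *For locally solvable $R$, we have $G(R)\cong G(\Lambda)$ if and only if $R$ is solvable.*

(b) *There is a 3-variable first-order sentence, true in $G(\Lambda)$, each model of which is isomorphic to $G(R)$ for some locally solvable $R$.*

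(c) *If $R$ is $(k+1)r$-consistent, then $R$ is locally solvable and $G(R)\equiv_kG(\Lambda)$.*

*Proof.* (a) An isomorphism $G(\Lambda)\to G(R)$ acts on the gadgets as left multiplication by some tuple $g$. Then $g\Lambda_c=R_c$ for every $c$, so $g$ is a solution. Conversely, left multiplication by a solution is an isomorphism.

(b) The *block* of a test $t$ is the subgraph induced by the class of $t$, the classes of the constraints $c\in t$, and the gadgets of the variables in $S_t$.

Fix a vertex $z$ in the class of $t$ in $G(\Lambda)$. Every vertex of the block is defined by a 3-variable formula with parameter $z$. Indeed, $z$ has exactly one neighbor in each $\Gamma_v$ with $v\in S_t$. The rest of the gadget is reached from this neighbor along walks with prescribed colors. Each remaining vertex is determined by its color and its neighbors in the gadgets.

Three variables therefore suffice to say: there is a $z$ for which these formulas define distinct single vertices, which exhaust the colors of the block and have the same colors and adjacencies as in $G(\Lambda)$. Take the conjunction over all $t$. Add that there are no other colors, and that edges occur only between pairs of classes that are joined in $G(\Lambda)$.

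Let $H$ be a model, and identify each of its gadgets with the standard one. For each $t$ there is an isomorphism from the block of $t$ in $G(\Lambda)$ to the block of $t$ in $H$. It acts on the gadgets as left multiplication by some $\tau_t\in\Gamma_{S_t}$.

Label each vertex in a test class of $H$ by its tuple of neighbors, and let $R_c$ be the set of labels in the class of $c$. Then $R_c=\tau_t\Lambda_c$ whenever $c\in t$. The class of $t$ carries the labels $\tau_t\Lambda_t=R_t$, each once. So $R$ is locally solvable and $H\cong G(R)$.

(c) Local solvability follows from $P_{S_t}\subseteq R_t$. Give the classes in the gadget of $v$ the scope $\{v\}$. Duplicator maintains a tuple $g\in P_S$, where $S$ is the union of the scopes of the pebbled classes, such that each pebbled vertex is matched to its left translate by $g$.

When a pebble is lifted, she restricts $g$. Then, for each color class, with scope $S'$ say, she extends $g$ to an element of $P_{S\cup S'}$ and maps the class by left multiplication with this extension. This gives a bijection that maintains the invariant. The invariant implies that the position is a partial isomorphism. ∎

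## 3. Linear systems

A *checked system* is a pair $(A,B)$ of matrices with rows of bounded weight and $BA=0$. The columns of $A$ are its *unknowns*, the rows of $A$ its *equations*, and the rows of $B$ its *checks*. Its *size* is the total number of these. Put
$$\mathcal H(A,B)=\ker B/\operatorname{im}A.$$
Thus $\mathcal H$ consists of the right-hand sides that pass all checks, modulo the solvable ones.

Call $(A,B)$ *$(D,K)$-expanding* if every vector $x$ with $|x|\le D$ is congruent modulo $\operatorname{im}B^T$ to a vector of weight at most $K|A^Tx|$.

**Lemma 4.** *If $(A,B)$ is $(D,K)$-expanding, $D\ge2$ and $B\theta=0$, then the system $Au=\theta$ is $\lfloor D/(2K)\rfloor$-consistent.*

*Proof.* For $|S|\le D/(2K)$, let $\mathcal E_S$ be the set of equations $(A^Tx)\cdot u=x\cdot\theta$ with $|x|\le D/2$ and $A^Tx$ supported in $S$. Such an equation depends only on $x$ modulo $\operatorname{im}B^T$.

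The sum of two members of $\mathcal E_S$ comes from a vector of weight at most $D$. By expansion, that vector can be replaced by one of weight at most $K|S|\le D/2$. So $\mathcal E_S$ is a vector space. It does not contain the equation $0=1$, because $|x|\le D$ and $A^Tx=0$ force $x\in\operatorname{im}B^T$.

Let $P_S\ne\emptyset$ be its solution set. Every original equation supported in $S$ belongs to $\mathcal E_S$. For $S\subseteq S'$, the space $\mathcal E_S$ consists of exactly the members of $\mathcal E_{S'}$ supported in $S$. Hence $P_S$ is the projection of $P_{S'}$. ∎

Consider a multigraph with a list of elements of its cycle space, called *faces*. Let $\partial_1$ be its vertex–edge incidence matrix and $\partial_2$ its edge–face incidence matrix. Then $\partial_1\partial_2=0$, and $\partial_1^TS$ is the cut of a vertex set $S$.

**Lemma 5.** *Let $r$ be constant and let $T_0$ be a bounded-degree graph with $O(L^r)$ vertices. In polynomial time one can construct a connected bounded-degree multigraph $T\supseteq T_0$, with $O(L^{r+1})$ vertices and faces, such that:*

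(i) *every edge lies in boundedly many faces;*

(ii) *for every edge set $y$ there is a vertex set $S$ with $|y+\partial_1^TS|\le O(L)\,|\partial_2^Ty|$;*

(iii) *$\min(|S|,|V(T)\setminus S|)\le O(L)\,|\partial_1^TS|$ for every vertex set $S$.*

*In particular, $\ker\partial_1=\operatorname{im}\partial_2$.*

*Proof.* Choose $s=O(L)$ with $s^r\ge|V(T_0)|$. Place $V(T_0)$ in the bottom layer $[s]^r\times\{1\}$ of the grid $[s]^{r+1}$. Let $T$ be this grid with the edges of $T_0$ added as new edges.

We first route the edges of $T_0$ through the grid so that each grid edge is used boundedly often. Split them into boundedly many matchings, and extend each matching to a permutation of $[s]^r$.

Every permutation of $[s]^r$ is a product of $2r-1$ permutations that each change only one coordinate [2]. Indeed, König's edge-coloring theorem factors a permutation of $P\times Q$ into three permutations, changing only the $P$-, $Q$- and $P$-coordinate respectively, and one applies induction to the middle factor.

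To route a permutation that changes only coordinate $j$, send each point $a$ up to height $a_j$, along direction $j$, and down again. This uses each grid edge at most twice.

The faces are the unit squares of the grid and, for each edge of $T_0$, the sum of that edge and its route. This gives (i).

For grid points $o$ and $a$, the *canonical path* from $o$ to $a$ corrects the coordinates in order. Given $y$, let $S_o$ be the set of those $a$ whose canonical path from $o$ meets $y$ an odd number of times.

The canonical paths from $o$ to the two ends of a grid edge, together with that edge, bound a strip of unit squares. The value of $y+\partial_1^TS_o$ on the edge is the sum of $\partial_2^Ty$ over this strip.

A square in directions $j<j'$ lies in the strip for at most $s^{r+2}$ pairs ($o$, edge). This is because the square determines the direction $j$ of the edge, the coordinates of the edge before $j'$, and the coordinates of $o$ after $j'$. Averaging over the $s^{r+1}$ choices of $o$, we find one for which $y'=y+\partial_1^TS_o$ contains at most $s|\partial_2^Ty|$ grid edges.

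If an edge of $T_0$ lies in $y'$, then either its face lies in $\partial_2^Ty$ or its route meets $y'$. Since the routes have bounded congestion, (ii) follows.

Each grid edge lies on at most $s^{r+2}$ canonical paths. Hence $|S|\,|V(T)\setminus S|\le s^{r+2}|\partial_1^TS|$, which gives (iii).

Finally, (ii) implies $\ker\partial_2^T=\operatorname{im}\partial_1^T$. Taking orthogonal complements gives the last assertion. ∎

The next lemma enforces one global parity condition by local checks, while keeping most of the expansion.

**Lemma 6.** *Let $(A,B)$ be $(D,K)$-expanding with $K\ge1$. Suppose that $A^Tz=0$, that $|z|=O(L^r)$, and that each unknown occurs in boundedly many equations of $z$. One can add $O(L^{r+1})$ unknowns, equations and checks, leaving the old equations and checks unchanged, so that the new checked system $(A',B')$ has these properties:*

(a) *restriction maps $\mathcal H(A',B')$ isomorphically onto $\{[\theta]\in\mathcal H(A,B):z\cdot\theta=0\}$;*

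(b) *$(A',B')$ is $(\Omega(D/L),O(KL))$-expanding.*

*Proof.* Let $T_0$ be the incidence graph between the equations in $z$ and the unknowns occurring in them. Take $T$ from Lemma 5.

For an assignment $u$, let $\rho u$ be the edge vector with value $u_a$ on each edge of $T_0$ at the unknown $a$, and zero on the other edges. For a right-hand side $\theta$, let $\iota\theta$ be the vertex vector with value $\theta_i$ at each $i\in z$, and zero elsewhere. Each unknown has even degree in $T_0$, so $\partial_1\rho=\iota A$. Define
$$A'(u,s)=(Au,\ \rho u+\partial_2s),\qquad B'(\theta,c)=(B\theta,\ \iota\theta+\partial_1c).$$
Then $B'A'=0$, and all rows have bounded weight.

(a) Since $T$ is connected, the equation $\partial_1c=\iota\theta$ is solvable exactly when $z\cdot\theta=0$. This identifies the image. If $(\theta,c)\in\ker B'$ and $\theta=Au$, then $c+\rho u\in\ker\partial_1=\operatorname{im}\partial_2$. So $(\theta,c)\in\operatorname{im}A'$, which proves injectivity.

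(b) Given $(x,y)$, put
$$\sigma=|A'^T(x,y)|=|A^Tx+\rho^Ty|+|\partial_2^Ty|.$$
Choose $S$ minimizing the weight of $y'=y+\partial_1^TS$. Then $|y'|=O(L\sigma)$ and $|\partial_1^TS|\le2|y|$. After complementing $S$ if necessary, $|S|=O(L|y|)$.

Put $x'=x+\iota^TS$. Then $(x',y')\equiv(x,y)$ modulo $\operatorname{im}B'^T$, so
$$|A^Tx'|\le\sigma+|\rho^Ty'|=O(L\sigma).$$
If $|x|+|y|$ is at most a sufficiently small multiple of $D/L$, then $|x'|\le D$. In that case $x'$ can be reduced modulo $\operatorname{im}B^T$ to weight $O(KL\sigma)$. ∎

## 4. A linear system with a product

The following proposition is proved in Section 6.

**Proposition 7.** *In time polynomial in $L$ one can construct matrices $X\in\mathbb F_2^{I\times E}$ and $Z\in\mathbb F_2^{I\times F}$ such that:*

* *$L\le|I|$ and $|I|,|E|,|F|=O(L^{d+2})$;*
* *all rows and columns have bounded weight, and $X^TZ=0$;*
* *$\ker Z^T/\operatorname{im}X$ has dimension 4;*
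* *both $(X,Z^T)$ and $(Z,X^T)$ are $(\Omega(L^d),O(1))$-expanding.*

**Proposition 8.** *In polynomial time one can construct a checked system $(A,B)$ of size $O(L^{d+3})$ with the following properties. Its unknowns include $E\sqcup F$, and its equations include two copies of $I$. Write $\alpha(\theta)$ and $\beta(\theta)$ for the restrictions of a right-hand side $\theta$ to these two copies.*

(i) *$\alpha(Au)=Xu_E$ and $\beta(Au)=Zu_F$.*

(ii) *$\mathcal H(A,B)\cong\mathbb F_2$. Writing $[\theta]\in\mathbb F_2$ for the class of $\theta$, we have*
$$\alpha(\theta)\cdot\beta(\theta')=[\theta]\,[\theta']\qquad\text{for all }\theta,\theta'\in\ker B.$$

(iii) *For every $\theta\in\ker B$, the system $Au=\theta$ is $\Omega(L^{d-14})$-consistent.*

*Proof.* Let $(A_0,B_0)$ be the direct sum of $(X,Z^T)$ and $(Z,X^T)$. It is $(\Omega(L^d),O(1))$-expanding. The dot product induces a nondegenerate pairing between $\ker Z^T/\operatorname{im}X$ and $\ker X^T/\operatorname{im}Z$. So $\mathcal H(A_0,B_0)$ has dimension 8 and contains a class $[(\alpha^*,\beta^*)]$ with $\alpha^*\cdot\beta^*=1$.

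Every linear functional on $\mathcal H(A_0,B_0)$ is the dot product with some $z\in\ker A_0^T$. Choose seven such functionals whose common kernel is spanned by $[(\alpha^*,\beta^*)]$. Apply Lemma 6 to each in turn, with $r=d+2$. Its hypotheses persist, because each $z$ is supported on the original equations, which never change.

The resulting system satisfies (i) and (ii). It is $(\Omega(L^{d-7}),O(L^7))$-expanding, so Lemma 4 gives (iii). ∎

## 5. The reduction

### 5.1 The source problem

We reduce from the following problem. Given linear forms $\lambda_j,\mu_j$ $(1\le j\le M)$ on $\mathbb F_2^N$, each with at most four terms, decide whether
$$\lambda_j(\xi)\,\mu_j(\xi)=0\qquad(1\le j\le M)\tag{Q}$$
has a solution $\xi\ne0$.

This problem is NP-hard. Take an instance of positive 1-in-3 SAT [16] in which every variable occurs, and add a variable $t$. For each clause $\{x,y,z\}$ impose
$$xy=xz=yz=0,\qquad(x+y+z+t)^2=0.$$
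If $t=0$, all variables vanish. If $t=1$, the equations say that exactly one variable in each clause is true.

### 5.2 The coset system

Let $\mathbb D=\mathbb F_2^3$ with the multiplication
$$(p,q,w)(p',q',w')=(p+p',\ q+q',\ w+w'+pq').$$
This is the dihedral group of order 8. Put $\bar w=w+pq$. The $\bar w$-value of the product above is $\bar w+\bar w'+qp'$.

Take $X,Z,A,B$ from Section 4. Write $e\sim i$ if $X_{ie}=1$, and $f\sim i$ if $Z_{if}=1$. These relations define a bounded-degree graph $T_0$ on $I\sqcup E\sqcup F$. Let $T\supseteq T_0$ be given by Lemma 5. Say that $e\in E$ and $f\in F$ *overlap* if they have a common neighbor in $T_0$.

**Variables.**

* For each $h\le N$, a copy $u^h$ of the unknowns of $A$. Each entry has group $\mathbb F_2$.
* For each $j\le M$ and each overlapping pair $e,f$, a variable $g^j_{ef}=(p^j_{ef},q^j_{ef},w^j_{ef})$ with group $\mathbb D$.
* For each $j\le M$, a vector $s^j$ of $\mathbb F_2$-variables indexed by the faces of $T$.

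**Constraints.** We define a system $\Sigma(\theta,c)$. Its parameters are right-hand sides $\theta^1,\dots,\theta^N$ for $A$ and edge vectors $c^1,\dots,c^M$ of $T$. For a linear form $\lambda$, let $u^\lambda$ and $\theta^\lambda$ be the corresponding linear combinations of the $u^h$ and of the $\theta^h$.

(C1) For each $h$ and each equation $i$ of $A$: $\ (Au^h)_i=\theta^h_i$.

The remaining constraints are imposed for each $j$. We drop the index $j$ and put $\alpha=\alpha(\theta^\lambda)$ and $\beta=\beta(\theta^\mu)$.

(C2) For each overlapping pair: $\ p_{ef}=u^\lambda_e$ and $q_{ef}=u^\mu_f$.

(C3) For each edge $y=\{i,e\}$ of $T_0$: the values $p_{ef}$ with $f\sim i$ are all equal, and
$$\sum_{f\sim i}q_{ef}=\beta_i,\qquad\sum_{f\sim i}w_{ef}+(\partial_2s)_y=c_y.$$

(C4) For each edge $y=\{i,f\}$ of $T_0$: the values $q_{ef}$ with $e\sim i$ are all equal, and
$$\sum_{e\sim i}p_{ef}=\alpha_i,\qquad\sum_{e\sim i}\bar w_{ef}+(\partial_2s)_y=c_y.$$

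(C5) For every other edge $y$ of $T$: $\ (\partial_2s)_y=c_y$.

**Claim 9.** *With all parameters zero, each constraint defines a subgroup $\Lambda$. If $\tau$ satisfies the constraint for some parameter values, then the solution set for those values is $\tau\Lambda$.*

*Proof.* Constraints (C1), (C2) and (C5) prescribe values of homomorphisms.

For (C3), work in the subgroup where all the $p_{ef}$ have a common value $p$. Denote the two left-hand sides by $Q$ and $W$. Then
$$Q(\tau g)=Q(\tau)+Q(g),\qquad W(\tau g)=W(\tau)+W(g)+p(\tau)Q(g).$$
So $\tau g$ and $\tau$ have the same values of $Q$ and $W$ exactly when $Q(g)=W(g)=0$. Both assertions follow. The case (C4) is symmetric, using $\bar w$. ∎

The subgroups of our coset system are those defined by $\Sigma(0,0)$.

**Tests.** Besides the single constraints, there are two kinds of tests.

(T1) For each $h$ and each row of $B$: the constraints (C1) on $u^h$ for the equations in that row.

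(T2) For each $j$ and each vertex $v$ of $T$: the constraints (C3)–(C5) for the edges at $v$, and the constraints (C2) for all $\mathbb D$-variables occurring in them. If $v=i\in I$, include also the constraints (C1) for both copies of $i$ and all $h$ occurring in $\lambda_j$ or $\mu_j$.

All groups, scopes and tests have bounded size. Hence $G=G(\Lambda)$ has bounded color classes and $O((N+M)L^{d+3})$ vertices.

**Claim 10.** *If the test (T2) for $j$ and $v$ has a solution in $\Sigma(\theta,c)$, then*
$$(\partial_1c)_v=\begin{cases}\alpha_i\beta_i&\text{if }v=i\in I,\\0&\text{otherwise.}\end{cases}$$

*Proof.* Add the equations for $c_y$ over the edges $y$ at $v$. The $s$-terms cancel, since $\partial_1\partial_2=0$. At $v=i\in I$, what remains is
$$\sum_{e\sim i}\sum_{f\sim i}(w_{ef}+\bar w_{ef})=\Big(\sum_{e\sim i}u_e^\lambda\Big)\Big(\sum_{f\sim i}u_f^\mu\Big)=\alpha_i\beta_i.$$
At $v=e\in E$, what remains is $\sum_f(X^TZ)_{ef}\,w_{ef}=0$. The case $v\in F$ is symmetric. At any other vertex nothing remains. ∎

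### 5.3 Soundness

**Lemma 11.** *If (Q) has only the zero solution, then every locally solvable twist is solvable.*

*Proof.* Let $R$ be locally solvable. Left-multiplying all its cosets by one fixed tuple affects neither solvability nor local solvability. Each $g^j_{ef}$ occurs in exactly one constraint (C2). By translating these variables, we may therefore assume that the constraints (C2) are untwisted.

The cosets of the constraints (C1) determine vectors $\theta^h$, and the tests (T1) give $B\theta^h=0$.

Consider a solution of the test (T2) at $i\in I$. By (C1), (C2) and Proposition 8(i), it satisfies the first two conditions of (C3) or (C4) at every edge of $T_0$ at $i$. By Claim 9, the coset at such an edge $y$ has the form (C3) or (C4) for some value $c_y$. The cosets at the other edges have the form (C5). Thus $R=\Sigma(\theta,c)$ for some $c$.

Put $\xi_h=[\theta^h]$. Fix $j$ and sum Claim 10 over all vertices. Every edge is counted twice, so Proposition 8(ii) gives
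$$0=\alpha(\theta^{\lambda_j})\cdot\beta(\theta^{\mu_j})=\lambda_j(\xi)\mu_j(\xi).$$
Hence $\xi$ solves (Q), and so $\xi=0$. We can therefore choose $u^h$ with $Au^h=\theta^h$ for every $h$.

For each $j$, put $g_{ef}=(u_e^\lambda,u_f^\mu,0)$ and, provisionally, $s=0$. This tuple solves $\Sigma(\theta,\tilde c)$ for some $\tilde c$. Claim 10 gives $\partial_1\tilde c^j=\partial_1c^j$. By Lemma 5, $c^j+\tilde c^j=\partial_2s^j$ for some $s^j$. With these values of $s^j$, the tuple solves $R$. ∎

### 5.4 Completeness

**Lemma 12.** *If (Q) has a solution $\xi\ne0$, then some unsolvable twist is $\Omega(L^{d-14})$-consistent.*

*Proof.* Fix $\theta^*\in\ker B$ with $[\theta^*]=1$. Put $\theta^h=\xi_h\theta^*$ and consider $\Sigma(\theta,0)$. This system is unsolvable, because it contains the equations $Au^h=\theta^*$ for some $h$.

An assignment $u$ to the unknowns of $A$ induces the assignment
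$$u^h=\xi_hu,\qquad g^j_{ef}=\big(\lambda_j(\xi)u_e,\ \mu_j(\xi)u_f,\ 0\big),\qquad s^j=0.$$
Since $\lambda_j(\xi)\mu_j(\xi)=0$, both $w^j_{ef}$ and $\bar w^j_{ef}$ vanish.

Define the *shadow* of $u^h_a$ to be $\{a\}$, that of $g^j_{ef}$ to be $\{e,f\}$, and that of an $s$-variable to be empty. For a set $S$ of variables, let $\hat S$ be the union of their shadows, so that $|\hat S|\le2|S|$.

By Proposition 8(iii), some family $(P_U)$ witnesses that $Au=\theta^*$ is $b$-consistent, with $b=\Omega(L^{d-14})$. For $|S|\le b/2$, let $P'_S$ consist of the assignments to $S$ induced by the members of $P_{\hat S}$. These sets are nonempty and project onto one another.

Their members satisfy every constraint whose scope lies in $S$. This is immediate for (C1), (C2) and (C5). In (C3), the $p$-values are equal and the last equation reads $0=0$. The remaining equation is $\mu_j(\xi)$ times
$$\sum_{f\sim i}u_f=\beta(\theta^*)_i,$$
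which is an equation of $Au=\theta^*$ supported in $\hat S$. The case (C4) is symmetric.

In particular, every single constraint has a solution. So $\Sigma(\theta,0)$ is a twist by Claim 9, and it is $\lfloor b/2\rfloor$-consistent. ∎

### 5.5 Proof of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Choose $d$ with $d-14>(1-\varepsilon)(d+4)$. Convert $\varphi$ to a system (Q). Let $L$ be the least power of two exceeding $N+M$, $|\varphi|$ and a sufficiently large constant. Then $G$ has $n$ vertices, where $L\le n=O(L^{d+4})$.

If $\varphi$ is unsatisfiable, Lemma 11 and Lemma 3(a,b) show that $G$ is defined by a 3-variable first-order sentence. So $\dim G\le2$.

If $\varphi$ is satisfiable, Lemma 12 and Lemma 3(a,c) give a graph $H\not\cong G$ with $H\equiv_kG$ for some $k=\Omega(L^{d-14})$. So $\dim G\ge n^{1-\varepsilon}$.

To remove the colors $1,\dots,r$, form a graph $G^+$ as follows. Add a path $a_0a_1\cdots a_r$, and join $a_i$ to all vertices of color $i$. Add a hub adjacent to all the $a_i$ and to $n+3$ new leaves.

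The hub is the unique vertex of maximum degree. The $a_i$ are its non-leaf neighbors, and $a_0$ is the only one of them of degree 2. So each $a_i$ and each original color class is definable in $C^2$.

Consequently, every graph that is $\equiv_2$-equivalent to $G^+$ has the form $H^+$ with $H\equiv_2G$. Also, $G^+\cong H^+$ implies $G\cong H$. Finally, $G\equiv_kH$ implies $G^+\equiv_kH^+$, since Duplicator can play the identity on the new vertices. As $G^+$ has $O(n)$ vertices, the colored statement for $\varepsilon/2$ gives the uncolored statement for $\varepsilon$. ∎

*Proof of Corollary 2.* For the hardness in part 1, take $\varepsilon=1/2$ and pad $\varphi$ so that $\sqrt n>k$. For membership in coNP, guess a graph $H$ and verify that $H\equiv_kG$ and $H\not\cong G$. The latter takes polynomial time for bounded color classes [7].

Part 2 follows from Theorem 1 applied with $\varepsilon/2$.

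For part 3, a graph is identified by 2-WL if and only if its coherent closure is separable [6]. This closure is computable in polynomial time, and its fibers refine the color classes.

For part 4, the graph $G$ is definable with three variables and no counting when $\varphi$ is unsatisfiable. It is not definable in $C^k$ when $\varphi$ is satisfiable and sufficiently padded. ∎

## 6. Proof of Proposition 7

We work over $\mathbb F=\mathbb F_4$ and pass to $\mathbb F_2$ at the end. Put
$$\ell=L^d,\qquad\mathcal R=\mathbb F[\zeta]/(\zeta^\ell-1),\qquad\pi=\zeta+1.$$
Thus $\mathcal R$ is the group algebra of $\mathbb Z_\ell$. Since $\ell$ is a power of two, $\mathcal R=\mathbb F[\pi]/(\pi^\ell)$. Matrices over this ring have Smith normal forms. A square matrix has a kernel of $\mathbb F$-dimension one exactly when its Smith form is $\operatorname{diag}(\pi,1,\dots,1)$, that is, when its determinant is $\pi$ times a unit.

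### 6.1 Local codes

A pair of codes $C_1,C_2\le\mathbb F^\Delta$ is *$\kappa$-product-expanding* if every matrix
$$x\in C_1\otimes\mathbb F^\Delta+\mathbb F^\Delta\otimes C_2=(C_1^\perp\otimes C_2^\perp)^\perp$$
is a sum of at most $|x|/(\kappa\Delta)$ single columns from $C_1$ and single rows from $C_2$.

Kalachev and Panteleev [10, Theorem 1] proved that, over a fixed finite field, there is a constant $\kappa>0$ such that a uniformly random pair of codes of dimension $\Delta/2$ is $\kappa$-product-expanding with probability tending to 1 as $\Delta\to\infty$.

Fix such a $\kappa\le1$ and put $\eta=\kappa^2/10$. For every large even $\Delta$, we can then fix codes $C_1,C_2$ of dimension $\Delta/2$ such that both $(C_1,C_2)$ and $(C_1^\perp,C_2^\perp)$ are $\kappa$-product-expanding.

We may also assume that neither code is a coordinate subspace. Each then has two distinct *information sets*, that is, sets of coordinates onto which it projects bijectively.

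A *copy* of a code is obtained by permuting its coordinates and scaling them by nonzero elements. Both expansion properties persist when $C_1$ and $C_2$ are replaced by copies.

### 6.2 Expanders with a one-dimensional Tanner code

**Lemma 13.** *For a suitable constant $\Delta$ and each $C\in\{C_1,C_2\}$, one can construct in polynomial time:*

* *a $\Delta$-regular bipartite multigraph $Y$ on $O(L\ell)$ vertices, with a free action of $\mathbb Z_\ell$ that preserves its sides $0$ and $1$;*
* *an invariant choice of a copy $C_v$ of $C$ on the edges at each vertex $v$.*

*They satisfy the following.*

(a) *The adjacency matrix $A_Y$ satisfies $\phi^TA_Y\phi\le\eta\Delta\|\phi\|_2^2$ for every real vector $\phi$ supported on at most $\eta\ell/3$ vertices.*

(b) *The spaces $P^a=\bigoplus_{v\text{ on side }a}C_v\le\mathbb F^{E(Y)}$ satisfy $\dim_{\mathbb F}(P^0\cap P^1)=1$.*

*Proof.* **The graph.** Consider the Cayley multigraph of $\mathbb Z_\ell$ with the $2dL$ generators $\pm aL^j$, where $0\le a<L$ and $0\le j<d$. For a nontrivial character $\chi$, base-$L$ expansion gives
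$$\prod_j\sum_a\chi(aL^j)=\sum_{g\in\mathbb Z_\ell}\chi(g)=0.$$
So one of the $d$ factors vanishes. Hence all nontrivial normalized eigenvalues have absolute value at most $1-1/d$.

The zig-zag product of two graphs with such bounds $\lambda_1$ and $\lambda_2$ has the bound $\lambda_1+\lambda_2+\lambda_2^2$ [15]. Take the zig-zag product with an explicit expander on $2dL$ vertices, of constant even degree and with $\lambda_2\le1/(3d)$. The result has constant degree and a constant spectral gap, and translations act freely on it.

Now take a sufficiently large constant power, and then the bipartite double cover. This gives a graph $Y$ of large constant even degree $\Delta\ge6/\eta$, whose second largest eigenvalue is at most $\eta\Delta/3$.

For $\phi$ as in (a), the component along the constant vector has squared norm at most $(\eta/3)\|\phi\|_2^2$. So (a) holds with $2\eta/3$ in place of $\eta$.

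Describe $Y$ as a lift of $\bar Y=Y/\mathbb Z_\ell$. Each edge $e=vv'$ of $\bar Y$, with $v$ on side 0, has a *voltage* $\gamma_e$, and its lifts join $(v,g)$ to $(v',g-\gamma_e)$. Changing one voltage changes $A_Y$ by a matrix of norm at most $2\le\eta\Delta/3$. So (a) survives one such change.

**The codes.** Properly color the edges of $\bar Y$ with the colors $1,\dots,\Delta$. Let $I_1\ne I_2$ be information sets of $C$. Both have size $\Delta/2$, so some permutation of the colors maps each of them to its complement.

Place $C$ at the vertices on side 0. Place the permuted code at the vertices on side 1, scaling the coordinate of each edge $e$ by a parameter $t_e$. Lift these codes to $Y$.

Identify $\mathbb F^{E(Y)}$ with $\mathcal R^{E(\bar Y)}$. Stacking the generator matrices of $P^0$ and $P^1$ gives a square matrix $\mathcal M$ over $\mathcal R$ whose left kernel is isomorphic to $P^0\cap P^1$. Laplace expansion gives
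$$\det\mathcal M=\sum_Jm_J\prod_{e\in J}t_e\zeta^{\gamma_e},\qquad m_J\in\mathbb F.$$
Here $J$ ranges over the sets containing half of the edges of $\bar Y$. We have $m_J\ne0$ exactly when $J$ gives an information set at every vertex on side 1 and its complement gives one at every vertex on side 0. In particular $m_{J_1},m_{J_2}\ne0$, where $J_i$ is the set of edges whose color is not in $I_i$.

Choose $e\in J_1\setminus J_2$. Modulo $\pi$, the determinant equals $at_e+b$, where $a$ and $b$ are multilinear polynomials in the other parameters. The polynomial $a$ is nonzero at the indicator vector of $J_1\setminus\{e\}$, and $b$ is nonzero at that of $J_2$.

We merge these two points one coordinate at a time. In each coordinate, keeping $a$ nonzero at the first point excludes at most one value, and keeping $b$ nonzero at the second excludes at most one. Since $\mathbb F$ has three nonzero elements, we can give both points the same nonzero value there. Evaluating $a$ and $b$ only requires determinants. So in polynomial time we find nonzero parameters with $ab\ne0$.

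Set $t_e=b/a$. Then $\pi$ divides $\det\mathcal M$. Increasing $\gamma_e$ by one changes $\det\mathcal M$ by $\pi$ times a unit, because $at_e\ne0$. Hence, either before or after this change, $\det\mathcal M$ is $\pi$ times a unit. This gives (b). ∎

### 6.3 The quantum code and its dimension

Apply Lemma 13 to $C_1$ and $C_2$, obtaining graphs $Y_1,Y_2$ and spaces $P_1^a,P_2^a$. Form the square complex $(Y_1\times Y_2)/\mathbb Z_\ell$, where $\zeta$ acts on the first factor and $\zeta^{-1}$ on the second. It has $m$ squares, where $\ell\le m=O(L^{d+2})$. The space of $\mathbb F$-valued functions on its squares is
$$\mathbb F^{E(Y_1)}\otimes_{\mathcal R}\mathbb F^{E(Y_2)}.$$

A vertex $v=[v_1,v_2]$ has type $00$, $01$, $10$ or $11$, according to the sides of $v_1$ and $v_2$. Call the types $00$ and $11$ *even*, and the other two *odd*. Each square has one corner of each type. Each edge joins an even vertex to an odd vertex.

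The squares at $v$ form a $\Delta\times\Delta$ array. Its columns and rows correspond to the $2\Delta$ edges at $v$, and carry the codes $C_{v_1}$ and $C_{v_2}$ respectively. Thus each edge carries a code on the $\Delta$ squares containing it, and this code is the same at both endpoints. Define
$$\mathcal X=\sum_{v\text{ odd}}C_{v_1}\otimes C_{v_2},\qquad\mathcal Z=\sum_{v\text{ even}}C_{v_1}^\perp\otimes C_{v_2}^\perp.$$

The squares common to an odd and an even vertex are partitioned by the edges joining these two vertices. On each such edge, the two local tensor codes restrict into the code of the edge and into its dual. Hence $\mathcal X\perp\mathcal Z$.

Each $P_i^a$ is a free direct summand of half rank in $\mathcal V_i=\mathbb F^{E(Y_i)}$. With tensor products over $\mathcal R$,
$$\mathcal X=P_1^0\otimes P_2^1+P_1^1\otimes P_2^0,$$
and each summand has $\mathbb F$-dimension $m/4$. Consider the natural maps
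$$\psi_1:P_1^1\to\mathcal V_1/P_1^0,\qquad\psi_2:P_2^0\to\mathcal V_2/P_2^1.$$
The intersection of the two summands is the common kernel of $\psi_1\otimes1$ and $1\otimes\psi_2$ on $P_1^1\otimes P_2^0$.

By Lemma 13(b), both $\psi_1$ and $\psi_2$ have Smith form $\operatorname{diag}(\pi,1,\dots,1)$. In the corresponding bases, the common kernel consists of the matrices supported on the entry $(1,1)$, with that entry annihilated by $\pi$. This space has dimension one. Thus $\dim\mathcal X=m/2-1$.

The space $(P_i^0)^\perp\cap(P_i^1)^\perp=(P_i^0+P_i^1)^\perp$ also has dimension one. So the same argument gives $\dim\mathcal Z=m/2-1$. Therefore
$$\dim_{\mathbb F}\mathcal Z^\perp/\mathcal X=2.$$

### 6.4 Expansion

**Lemma 14.** *Let $x$ be a function on the squares with $|x|\le\kappa\eta\Delta\ell/12$. Let $\sigma$ be the number of even vertices $v$ at which $x$ is not orthogonal to $C_{v_1}^\perp\otimes C_{v_2}^\perp$. Then $x$ is congruent modulo $\mathcal X$ to a vector of weight $O(\sigma)$.*

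*Proof.* We consider families $g=(g_e)$ in which $g_e$ is a word in the code of the edge $e$, viewed as a function on squares. Call $e$ *active* if $g_e\ne0$, and let $\|g\|$ be the number of active edges. Put $\bar g=\sum_eg_e$. Let $g^{00}$ be the same sum restricted to the edges at vertices of type $00$, and define $g^{11}$ likewise. Then $\bar g=g^{00}+g^{11}$.

**The initial family.** At the $\sigma$ exceptional even vertices, set all incident $g_e$ to zero. At every other even vertex, decompose the local array of $x$ into columns and rows by product expansion. Both $g^{00}$ and $g^{11}$ agree with $x$ outside the squares at exceptional vertices. Hence
$$|\bar g|\le\Delta^2\sigma,\qquad|x+g^{00}|\le\Delta^2\sigma,\qquad\|g\|\le\frac{2|x|}{\kappa\Delta}\le\frac{\eta\ell}6.$$

**Local minimization.** A *move* at a vertex $v$ chooses $t\in C_{v_1}\otimes C_{v_2}$ and adds each row and each column of $t$ to the corresponding $g_e$. A move preserves $\bar g$. It preserves $g^{00}$ if $v$ is even, and it adds $t\in\mathcal X$ to $g^{00}$ if $v$ is odd.

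Make moves as long as some move decreases $\|g\|$. It suffices to prove that the final family has $\|g\|=O(|\bar g|)$. Indeed, $x$ is congruent modulo $\mathcal X$ to a vector of weight at most $\Delta^2\sigma+\Delta\|g\|$.

Let $\delta(v)$ be the number of active edges at $v$. Any two decompositions of one array into columns and rows differ by a move. So minimality and product expansion give
$$\Big|\sum_{e\ni v}g_e\Big|\ge\kappa\Delta\,\delta(v).$$

**Counting.** Call a square *bad* if $\bar g$ is nonzero on it or two of its opposite edges are active. Let $b(v)$ count the bad squares at $v$, and put $W=\sum_vb(v)$.

Join two edges of the complex once for each square in which they are opposite. The resulting graph is a disjoint union of copies of $Y_1$ and $Y_2$. By Lemma 13(a), at most $\eta\Delta\|g\|/2$ squares have two opposite active edges. Thus
$$W\le4|\bar g|+2\eta\Delta\|g\|.\tag{1}$$

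Consider a square that lies in the support of $\sum_{e\ni v}g_e$ and is not bad. It has an active edge $vw$. Since $\bar g$ vanishes on the square, it also has an active edge not containing $v$. That edge is not opposite to $vw$, so it contains $w$. These two edges determine the square. Therefore
$$\kappa\Delta\,\delta(v)\le b(v)+\sum_{vw\text{ active}}\delta(w).\tag{2}$$

The edges of the complex in each of the two directions form a disjoint union of copies of $Y_1$ or of $Y_2$. The function $\delta$ is supported on at most $\eta\ell/3$ vertices. Multiply (2) by $\delta(v)\le2\Delta$, sum over $v$, and apply Lemma 13(a):
$$\kappa\Delta\sum_v\delta(v)^2\le2\Delta W+2\eta\Delta\sum_v\delta(v)^2.$$
Since $\eta\le\kappa/4$, this gives $\sum_v\delta(v)^2\le4W/\kappa$.

Now sum (2) without weights, and use (1) and $\eta=\kappa^2/10$:
$$2\kappa\Delta\|g\|\le W+\sum_w\delta(w)^2\le\frac{5W}\kappa\le\frac{20}\kappa|\bar g|+\kappa\Delta\|g\|.$$
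Hence $\|g\|\le20|\bar g|/(\kappa^2\Delta)$, as required. ∎

Dualizing all local codes and exchanging the sides of $Y_2$ gives the same statement with the roles of $\mathcal X$ and $\mathcal Z$ reversed.

### 6.5 Passing to $\mathbb F_2$

Write $\mathbb F_4=\{0,1,\omega,\omega^2\}$. The basis $\omega,\omega^2$ is orthonormal for the trace form. Use it to identify $\mathbb F_4^m$ with $\mathbb F_2^{2m}$. This identification preserves orthogonal complements of $\mathbb F_4$-subspaces and changes weights by a factor of at most two.

Let the columns of $X$ be $\mathbb F_2$-bases of the local tensor codes that define $\mathcal X$, and define $Z$ from $\mathcal Z$ in the same way. All rows and columns have bounded weight. Section 6.3 gives $X^TZ=0$ and $\dim_{\mathbb F_2}(\ker Z^T/\operatorname{im}X)=4$.

In Lemma 14 we have $\sigma\le|Z^Tx|$, so $(Z,X^T)$ is $(\Omega(L^d),O(1))$-expanding. By symmetry, so is $(X,Z^T)$. This proves Proposition 7 and completes the proof of Theorem 1. ∎

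## 7. Concluding remarks

For fixed $k$, identification lies in $\Pi_2^p$ [13], but coNP-hardness cannot be raised to $\Pi_2^p$-hardness unless the polynomial hierarchy collapses. The reason is that non-identification lies in AM: guess $H$, check that $H\equiv_kG$, and run the interactive protocol for graph non-isomorphism.

Our bound on the color class size is large, and we have not optimized it. By [13], the least size at which the problem becomes coNP-complete is at least 6, unless P = NP. Determining this threshold remains open. So does the question whether $n^{1-\varepsilon}$ can be replaced by $\Omega(n)$ in Theorem 1. Our results do not settle the separate problem, raised in [1], of recognizing compact graphs.
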